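\documentclass[a4paper]{article}
\usepackage{amssymb, amsmath, amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{maintheorem}{Theorem~\ref{thrm:main}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\Mod}{Mod}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\Nhat}{\widehat{N}}

\title{Comparing $3$--manifolds of bounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For each fixed $g$, we solve the homeomorphism problem for closed orientable $3$--manifolds given by genus $g$ Heegaard splittings in polynomial time in the bit-size of the gluing maps. It follows that links given as braids or plats on a fixed number of strands can be tested for isotopy in polynomial time.
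\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020):} 57K30, 57K20, 57K10, 68Q25

\section{Introduction}

Let $S$ be the boundary of a handlebody of genus $g$. Gluing two copies of this handlebody by $f \in \Mod(S)$ produces a closed oriented $3$--manifold $M_f$. We specify $f$ by a \emph{word}, that is, a product of powers of Dehn twists about curves from a fixed finite set, with the exponents written in binary.

Bell's simplification of triangulations \cite{Bell} allows many questions about curves on $S$ to be answered in polynomial time. Questions about $M_f$ are harder, since the same manifold also arises from:
\begin{itemize}
\item multiplying $f$ on either side by a map which extends over the handlebody,
\item stabilising the splitting, and
\item entirely different splittings.
\end{itemize}
We show that computations with curves can nevertheless overcome all of these.

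\begin{maintheorem}
Fix $g$. There is a polynomial-time algorithm which, given words $f, f' \in \Mod(S)$, decides whether there is an orientation-preserving homeomorphism $M_f \to M_{f'}$.
\end{maintheorem}

The input may equally be a pair of Heegaard diagrams in normal coordinates, as in \cite{EnnesMaria}. We deduce in Corollary~\ref{cor:links} that, for each fixed $n$, one can decide in polynomial time whether two $n$--strand braids have isotopic closures. As far as we know these results are new already for $g = 2$ and $n = 4$. The degree of the polynomial depends on $g$. We neither estimate it nor show how to compute the algorithm from $g$. For comparison:
\begin{itemize}
\item Kuperberg showed that the general problem is elementary recursive \cite{Kuperberg},
\item Lackenby showed that, when the genus is unrestricted, it is at least as hard as graph isomorphism \cite{LackenbyHard},
\item Lackenby also showed that recognising any one fixed link is in NP \cite{LackenbyMoves}, and
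\item Birman and Menasco classified the closures of $3$--strand braids \cite{BirmanMenasco}.
\end{itemize}

We describe a manifold as a fixed one which has been cut and reglued along several surfaces. If one of the gluing maps is short, when measured in the curve graph, then we trade it for boundedly many maps of simpler surfaces. The key result, Proposition~\ref{prop:peak}, says that any two ways of doing this can be reconciled. Since homeomorphic manifolds have a common description of bounded genus \cite{RubinsteinScharlemann, Johnson}, it follows that a description which cannot be simplified is essentially unique.

This is a peak reduction argument in the tradition of Whitehead and of the theory of roots \cite{HogAngeloniMatveev}. The closest earlier uniqueness results that we know of are for Heegaard splittings of large distance \cite{ScharlemannTomova} and for gluings of large height and bounded combinatorics along closed surfaces \cite{BMNS}. Our way of measuring a gluing map follows \cite{BMNS} and the analysis of the disk complex in \cite{MasurSchleimer}.

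Throughout, a quantity is \emph{bounded} if it has a bound that is independent of the input words and curves. An object is \emph{standard} if it belongs to a finite set that is independent of them. Any information about standard objects can be built into an algorithm.

\section{Curves}
\label{sec:curves}

For a compact, connected, oriented surface $Y$ let $\xi(Y) = 3\operatorname{genus}(Y) + |\partial Y| - 3$. We call $Y$ \emph{large} if $\xi(Y) \geq 1$ and \emph{small} otherwise. In this section $Y$ is fixed and large. Curves are essential and non-peripheral, and elements of $\Mod(Y)$ fix $\partial Y$ pointwise. We write $d$ for distance in the curve graph $\calC(Y)$, which is the Farey graph when $\xi(Y) = 1$. This graph is hyperbolic \cite{MMI}, and $d(a, b)$ is bounded in terms of $\iota(a, b)$.

We use the fact that each of the following can be computed in polynomial time:
\begin{itemize}
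\item the image of a curve under a word \cite{SSS}, and intersection numbers \cite{LackenbyCurves},
\item for a multicurve or multiarc $a$, its components and a word $h$ such that $h^{-1}(a)$ is standard up to multiplicity \cite[Theorem~3.7 and Section~4]{Bell} (see also \cite{Dynnikov}), and
\item a tight geodesic between two curves, and all tight paths of bounded length between them \cite{BellWebb}.
\end{itemize}
For the second item, note that a sequence of flips and twists gives a word because there are finitely many triangulations up to homeomorphism.

\begin{definition}
Suppose that $a$ and $e$ are multicurves in minimal position which fill $Y$. A curve is \emph{$R$--short} for $(a, e)$ if it can be drawn to meet $a$ at most $R$ times and each arc of $e - a$ at most $R$ times.
\end{definition}

\begin{lemma}
\label{lem:short}
We can compute in polynomial time a word $h$ such that, for bounded $R$, the $R$--short curves are sent to standard curves by $h^{-1}$. Conversely, $h$ sends standard curves to $R'$--short ones for a bounded $R'$. The length of an $R$--short curve is at most a bounded multiple of the total length of $a$ and $e$.
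\end{lemma}

\begin{proof}
First make $a$ standard. The normal coordinates of the multiarc $e - a$, and the twisting numbers of $e$ about $a$, are fixed piecewise linear functions of the intersection numbers of $e$ with standard curves \cite{FLP}. Make this multiarc standard using a word supported off $a$. Then twist about each component of $a$ until the twisting number is less than the number of strands crossing it. Let $\Gamma$ be the union of $a$ with one arc from each parallel class of $e - a$. This graph fills $Y$ and is now standard. The lemma follows, since a curve is $R$--short for a bounded $R$ exactly when it is homotopic to an edge path in $\Gamma$ of bounded length.
\end{proof}

\begin{corollary}
\label{cor:words}
In polynomial time we can:
\begin{enumerate}
\item list, up to boundary twists, the mapping classes taking one given filling pair of multicurves to another, and
\item rewrite a word which is supported in a fixed essential subsurface as words on the components of that subsurface.
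\end{enumerate}
\end{corollary}

\begin{proof}
Let $h$ and $h'$ be the words that Lemma~\ref{lem:short} gives for the two pairs. If $\phi$ takes one pair to the other then $h'^{-1} \phi h$ sends a standard filling pair to a standard pair. It is therefore standard up to boundary twists, which proves (1). For (2), apply (1) to the image of a filling pair in each large component. What remains is a multitwist about fixed curves. Its exponents can be read from intersection numbers after attaching one-holed tori to $\partial Y$.
\end{proof}

\subsection{Loops}

Realise curves as geodesics in a finite-area hyperbolic metric, and perturb away any triple points. Suppose that $c$ and $e$ are multicurves with at most two components. A \emph{$(c, e)$--loop} is a curve which runs at most twice along each edge of a graph $u \cup v$, where $u \subseteq c$ and $v \subseteq e$ each consist of at most two arcs and cross at most six times. These are a variant of the unicorns and bicorns of \cite{HPW, PrzytyckiSisto}, and we follow the arguments given there.

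\begin{lemma}
\label{lem:loops}
Any arcs $u \subseteq c$ and $v \subseteq e$ which cross exactly three times carry a loop. Every $(c, e)$--loop lies within bounded distance of any geodesic from a component of $c$ to a component of $e$.
\end{lemma}

\begin{proof}
Two geodesics cross at most once in the universal cover, and two simple ones cross at most twice in the cover corresponding to a cusp. So the image of $\pi_1(u \cup v)$ is neither trivial nor peripheral. A neighbourhood of $u \cup v$ has Euler characteristic $-1$. If it is a pair of pants then one of its boundary components is a loop, and otherwise a non-separating embedded cycle is. This argument also applies in a non-orientable surface.

For the second claim, let $\gamma$ be a loop carried by $u \cup v$ and let $z$ be any curve. If $z$ crosses each arc of $u$ and $v$ at most twice then $\iota(\gamma, z)$ is bounded. Otherwise take a minimal subarc of $z$ which crosses one of them three times. This gives a loop whose intersection number with $\gamma$ is bounded. Hence $\gamma$ is within a constant $C$ of either $z$, a $(c, z)$--loop or a $(z, e)$--loop. Taking $z$ to be a component of $c$, and then of $e$, reduces us to the case of connected $c$ and $e$. Repeatedly bisecting the geodesic then shows that $\gamma$ is within $O(1 + \log d(c, e))$ of it.

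Now let $D$ be the greatest distance from a $(z, z')$--loop to $[z, z']$, over all subsegments $[z, z']$ of the geodesic. Let $\gamma$ attain this. Cut its subsegment at distance $3D$ on either side of a point closest to $\gamma$, where possible. The cut points, and the loops of the two outer parts, are at least $D$ from $\gamma$. So if $D > 2C$ then $\gamma$ is within $2C$ of a loop of the middle part. Thus $D = O(\log D)$ and so $D$ is bounded.
\end{proof}

Loops also let us push every curve towards a given curve $e$. Let $v \subseteq e$ be an arc. If a curve $x$ crosses $v$ at most twice then set $x_v = x$. Otherwise let $x_v$ be a loop carried by $v$ and a subarc of $x$ which crosses $v$ exactly three times. Counting the vertices of the graphs involved gives:

\begin{lemma}
\label{lem:flow}
If $v \subseteq v'$ and $x$ crosses $v' - v$ at most once then $\iota(x_v, y_{v'})$ is bounded in terms of $\iota(x, y)$. If $v$ contains all of $x \cap e$ then $\iota(x_v, e)$ is bounded. \qed
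\end{lemma}

\subsection{Anchors}

\begin{definition}
An \emph{anchor} is a non-empty set $A$ of curves together with a subgroup $H \leq \Mod(Y)$ of one of the following types.
\begin{itemize}
\item \emph{Rigid:} $A$ consists of standard curves and $H$ is trivial.
\item \emph{Compressible:} $Y = \partial_+ C$ for a fixed compression body $C$ in which $\partial Y$ is incompressible. Then $A$ consists of the curves bounding disks in $C$, and $H$ consists of the maps which extend over $C$ fixing the rest of $\partial C$.
\item \emph{Twisted:} $Y$ is the horizontal boundary of a fixed twisted $I$--bundle over a surface $B$, with covering involution $\sigma$. Then $A = \{a : \iota(a, \sigma a) = 0\}$ and $H$ consists of the lifts of maps of $B$ fixing $\partial B$.
\end{itemize}
\end{definition}

The next lemma implies that anchors are quasiconvex; compare \cite{MMQuasiconvexity, RafiSchleimer}.

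\begin{lemma}
\label{lem:connected}
Any $a, a' \in A$ are joined by a sequence in $A$, lying within bounded distance of a geodesic $[a, a']$, in which each consecutive pair can be made standard by an element of $H$.
\end{lemma}

\begin{proof}
The rigid case is trivial. In the compressible case, repeatedly surger the disk bounded by $a$ along an outermost arc of the disk bounded by $a'$. At each stage keep the disk whose boundary consists of one arc of $a$ and one arc of $a'$. These curves are $(a, a')$--loops, consecutive ones are disjoint and the last is disjoint from $a'$. There are finitely many $H$--orbits of pairs of disjoint disks.

In the twisted case, project $a$ and $a'$ to curves $x$ and $e$ in $B$. Form the curves $x_v$ as $v$ grows from a point to all of $e$. Their lifts are $(a \cup \sigma a, a' \cup \sigma a')$--loops. By Lemma~\ref{lem:flow}, consecutive pairs fall into finitely many orbits. In both cases Lemma~\ref{lem:loops} completes the proof.
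\end{proof}

A word acts on the fundamental groupoid of $Y$ by straight line programs of polynomial size \cite{Schleimer}. The group $\pi_1(C)$ is a free product of free groups and surface groups. So, given a straight line program, in polynomial time we can decide whether it is trivial in $\pi_1(C)$ and find how far it moves a base vertex of the Bass--Serre tree \cite{HauboldLohrey, Schleimer}. In particular we can test membership of $A$.

\begin{lemma}
\label{lem:project}
Given a curve $e$, we can compute in polynomial time a curve $a \in A$ which is within bounded distance of every geodesic from $e$ to a point of $A$.
\end{lemma}

\begin{proof}
Again the rigid case is trivial. Write $\hat{a}$ for $a$ in the compressible case and for $a \cup \sigma a$ in the twisted case, and let $n = \iota(\hat{a}, e)$. Begin with a standard $a \in A$. As long as $\hat{a}$ and $e$ fill and there is an $R$--short curve $a' \in A$ with $\iota(\hat{a}', e) \leq 3n/4$, replace $a$ by $a'$. The constant $R$ is chosen below. There are $O(\log n)$ rounds, and by Lemma~\ref{lem:short} the bit-size grows by a bounded amount in each. So this takes polynomial time.

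Suppose that when this stops $a$ is far from a geodesic $[c, e]$, where $c \in A$. Then $\hat{a}$ and $e$ fill, $n \geq 512$ and $\iota(\hat{a}, \hat{c}) \geq 18$. We claim that there is an $a' \in A$ such that:
\begin{itemize}
\item $\hat{a}'$ runs at most twice along $\hat{a}$ and along at most $16$ arcs of $\hat{c} - \hat{a}$, and
\item the part running along $\hat{a}$ crosses $e$ at most $n/2$ times.
\end{itemize}
In the compressible case, surger $a$ along an outermost arc of the disk bounded by $c$, and keep the half of $a$ that meets $e$ less. In the twisted case work in $B$. Take a subarc of the image of $c$ which crosses the image of $a$ nine times. Some arc of the image of $a$ contains exactly three of these points and at most $n/4$ crossings with the image of $e$. Now lift the loop given by Lemma~\ref{lem:loops}.

Let $w$ be an arc of $\hat{c} - \hat{a}$. Any arc of $e$ which crosses $w$ three times must cross $\hat{a}$ more than $512$ times. Otherwise $a$ would be close to a $(\hat{c}, e)$--loop, and so close to $[c, e]$. Hence $w$ meets each arc of $e - \hat{a}$ at most twice, and meets $e$ at most $\max(2, n/256)$ times. Therefore $a'$ is $R$--short for a universal $R$, and
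\[ \iota(\hat{a}', e) \leq n/2 + 32 \cdot n/256 < 3n/4. \]
So the process had not stopped, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:absorb}
In polynomial time we can:
\begin{enumerate}
\item given a word which extends over $C$, compute words for the maps that it induces on $\partial_- C$, and
\item given $a \in A$, compute a word $h \in H$ such that $h^{-1}(a)$ is within bounded distance of a standard curve.
\end{enumerate}
\end{lemma}

\begin{proof}
We will use the following construction. Suppose that the fundamental group of a triangulated surface acts on a tree. Map the universal cover to the tree equivariantly, sending edges to geodesics and triangles to tripods. The preimage of the midpoints of the edges of the tree descends to a normal multicurve, the \emph{pullback}. Its normal coordinates are the lengths of these geodesics.

(1) After composing with a standard map, we may assume that each component $F$ of $\partial_- C$ is preserved. Retracting $C$ onto $F$ gives straight line programs for the induced map $\phi$ of $F$. If $F$ is a torus then $\phi$ is determined by homology. If $F$ has boundary then free reduction \cite{Schleimer} gives the images of curves and arcs, and so gives $\phi$ by Corollary~\ref{cor:words}.

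Otherwise let $\beta \subset F$ be a fixed non-separating curve. Choose a presentation of $\pi_1(F)$ with relator $x_1 \cdots x_{2k} x_1^{-1} \cdots x_{2k}^{-1}$ in which $\beta$ is dual to $x_1$. The lifts of $\beta$ are lines of reflection of the Cayley complex, so a geodesic word crosses each at most once. Distance in the tree dual to $\beta$ is therefore the number of occurrences of $x_1^{\pm 1}$ in a geodesic word. A straight line program for such a word can be computed in polynomial time \cite{HLS}. So we can compute the pullback of this tree under $\phi$, whose essential components are copies of $\phi^{-1}(\beta)$. Do this for a filling pair and apply Corollary~\ref{cor:words}, using homology to resolve the finite ambiguity.

(2) Suppose that the anchor is compressible. Write $a = h_0(a_0)$ where $a_0$ is standard. Take a standard triangulation in which $a_0$ and the components of $\partial Y$ are edges. Using its image under $h_0$, compute the pullback of the Bass--Serre tree of $\pi_1(C)$. Let $\Delta$ be the result of discarding trivial and parallel components. This is disjoint from $a$ and $\partial Y$, as these edges have length zero. Edge stabilisers are trivial, so $\Delta$ bounds disks in $C$. The fundamental group of each complementary region is a free factor which fixes a vertex. So these disks cut $C$ into balls and $\partial_- C \times I$.

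Make $\Delta$ standard. The retractions onto the components of $\partial_- C$ show which region contains which component. So, after a further standard map, we have a word $h_1$ which takes a standard disk system to $\Delta$ and extends over $C$. Compute the maps that it induces on $\partial_- C$ using (1), and cancel them by a word supported off the standard disk system. This gives $h$.

Now suppose that the anchor is twisted, and fix a $\sigma$--invariant multicurve $e$. If $a \cup \sigma a$ and $e$ do not fill then take $h = 1$. Otherwise let $h_1$ be the word given by Lemma~\ref{lem:short}. Since $\sigma$ preserves the set of $R$--short curves, $h_1^{-1} \sigma h_1$ is standard up to boundary twists. It is conjugate to $\sigma$, so for some standard $k$ the word $h_1 k$ commutes with $\sigma$ up to boundary twists. We compute these twists by Corollary~\ref{cor:words}. As $\sigma$ pairs up the components of $\partial Y$, we can cancel them by twisting about one component of each pair. This gives $h$.
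\end{proof}

\subsection{Acylindricity}

Finally we need an algorithmic form of the acylindricity of the action on $\calC(Y)$ \cite{Bowditch}. The tightening argument is due to Webb \cite{Webb}.

\begin{lemma}
\label{lem:acylindrical}
For each $r$ there is a $K$ with the following property. Given curves $x, y, x', y'$ with $d(x, y) \geq K$, we can compute in polynomial time a list of words which contains, up to boundary twists, every $\phi$ with $d(\phi x, x') \leq r$ and $d(\phi y, y') \leq r$.
\end{lemma}

\begin{proof}
By hyperbolicity we may move $y$ and $y'$ along geodesics towards $x$ and $x'$ so that $d(x, y) = K$, at the cost of increasing $r$ by an amount independent of $K$. In the Farey graph, $\phi$ must take a middle pair of consecutive convergents between $x$ and $y$ to such a pair between $x'$ and $y'$. So assume that $\xi(Y) \geq 2$.

Recall that a \emph{tight path} is a path of multicurves in which terms at least three apart fill, and each interior term is the boundary of the subsurface filled by its neighbours. Compute a tight geodesic from $x$ to $y$. Extend its image under $\phi$ by at most $r$ steps at each end to get a path from $x'$ to $y'$. Whenever two terms at least three apart fail to fill, shorten this path. Otherwise tighten its terms one at a time, which does not destroy tightness at the neighbouring terms \cite[Lemma~4.5]{MMII}. The path was within $4r$ of being geodesic, so there are at most $4r$ shortenings and each involves $O(r)$ terms. Hence we obtain a tight path having changed only $O(r^2)$ terms at each end.

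So if $K$ is large then $\phi$ takes two middle terms of our geodesic, which we choose to fill, to terms of a tight path of bounded length from $x'$ to $y'$. List these paths and apply Corollary~\ref{cor:words}.
\end{proof}

\section{Templates}

\begin{definition}
A \emph{template} is a closed oriented $3$--manifold, possibly disconnected, together with finitely many disjoint, compact, connected, oriented surfaces embedded in it. An \emph{instance} $J$ of a template assigns a word to each of these surfaces.
\end{definition}

Cutting along the surfaces and regluing by the words gives a closed manifold $M(J)$. Let $\calY(J) \subset M(J)$ be the union of the large surfaces. The \emph{complexity} $c(J)$ is the multiset of their values of $\xi$. We compare complexities lexicographically, after sorting them into decreasing order. This is a well-ordering.

A map of a small surface other than a torus is a product of boundary twists. Regluing by a power of a twist is a Dehn surgery, and so can be achieved by regluing along a torus. We therefore always replace the small surfaces of a template by tori.

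The \emph{body} $N(J)$ is the complement in $M(J)$ of an open neighbourhood of $\calY(J)$. Each large surface $Y$ contributes two \emph{faces} $Y^\pm$ to $\partial N(J)$, and each component of $\partial Y$ contributes an annular \emph{suture} between them. We identify $Y$ with $Y^+$ and regard its word $f$ as the gluing map $Y^- \to Y^+$. Cutting $N(J)$ along the tori of the template gives a manifold $\Nhat$ which does not depend on the words.

Two instances are \emph{isomorphic} if their pairs $(M, \calY)$ are related by an orientation-preserving homeomorphism. We \emph{simplify} a pair by:
\begin{itemize}
\item cutting along an essential sphere in the body and capping off with balls,
\item enlarging $\calY$ by a disk which compresses a suture, which we call \emph{capping},
\item forgetting a small component of $\calY$, or
\item discarding a $3$--sphere component that is disjoint from $\calY$.
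\end{itemize}
None of these changes the irreducible summands of $M$. A pair is \emph{reduced} if it cannot be simplified.

\begin{lemma}
\label{lem:root}
Each pair simplifies to a unique reduced pair.
\end{lemma}

\begin{proof}
Simplification terminates by Kneser's theorem and because capping and forgetting simplify $\calY$. We apply the diamond lemma, as in \cite{HogAngeloniMatveev}. Simplifications along disjoint spheres and disks commute with each other, and with forgetting and discarding. The one exception is a pair of disks for the same suture, and there the results agree after cutting along the sphere that they form. If two spheres or disks meet then surgery along an innermost circle gives a third, which is disjoint from one of them and meets the other less. So we may induct on the number of circles.
\end{proof}

We write $J \approx J'$ if these instances have the same reduced pair.

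\subsection{Pieces}

Suppose that $N$ is an irreducible body with incompressible sutures, possibly with additional torus boundary components. Each compressible face has a characteristic compression body $C$ \cite{Bonahon}. We call the components of $\partial_- C$ the \emph{thin faces} behind it. Removing these compression bodies leaves a manifold $N_0$ whose faces, thin or not, are incompressible. The geometric decomposition of the double of $N_0$ along its faces cuts $N_0$ along annuli and tori into \emph{pieces}. These are:
\begin{itemize}
\item $I$--bundles over surfaces of negative Euler characteristic,
\item Seifert fibred spaces, and
\item hyperbolic manifolds, which meet the faces in totally geodesic boundary.
\end{itemize}
This decomposition is canonical, and any essential homotopy between the faces can be deformed into pieces of the first two kinds \cite{JacoShalen, Johannson}.

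\begin{proposition}
\label{prop:geometric}
Fix a template. In polynomial time we can convert an instance $J$ into an instance $J^\flat$, of one of finitely many templates, whose pair is the reduced pair of $J$. Moreover, the compression bodies and $I$--bundle pieces of $N(J^\flat)$ are those of its $\Nhat$, and the hyperbolic pieces are Dehn fillings of those of $\Nhat$.

The conversion consists of boundedly many steps. Each step either simplifies along a sphere or disk in $\Nhat$, or passes to an isomorphic instance, up to simplifying components which contain no large surface. In the latter case the word on a large surface is either unchanged or multiplied by a map supported off a standard curve.
\end{proposition}

\begin{proof}
Whenever $\Nhat$ contains an essential sphere, or a disk compressing a suture, simplify along it. Otherwise decompose $\Nhat$ into pieces. Call a solid torus component of $\Nhat$ with no faces a \emph{plug}. A plug is attached to a piece $Q$, along a slope $s$ which we can compute. If $s$ is standard then we may \emph{fix} the plug, by building this filling into the template and removing its torus. We perform the following steps for as long as possible.
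\begin{enumerate}
\item If $Q$ is hyperbolic and $s$ is one of the finitely many slopes excluded by Thurston's Dehn filling theorem \cite{Thurston}, applied to the double of $Q$, then fix the plug.
\item Suppose that $Q = T^2 \times I$ and its other end is a thin face. Any map of this thin face extends over the compression body, acting on the large surface within a one-holed torus. Use such a map to make $s$ standard and then fix the plug.
\item Suppose that $Q$ is any other Seifert piece meeting a face of $N_0$, and that $s$ meets the fibre at most twice. A vertical annulus runs from the plug to this face and, if it is thin, onwards through the compression body to a large surface. Twist along this annulus to make $s$ standard and then fix the plug.
\item Suppose that $Q$ is Seifert and meets no face. Fix any plug whose slope is the fibre. If there are none then the union of $Q$ and its plugs is a Seifert space whose invariants we can compute. If it is a solid torus then replace it by a single plug. If it is closed then replace it by its irreducible summands and leave these alone from now on.
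\end{enumerate}
Each step reduces, lexicographically, the complexity, the number of tori, the number of essential spheres and the number of remaining pieces. Each has finitely many possible resulting templates. So by K\"onig's lemma there are boundedly many steps and finitely many templates.

At the end, attach each plug to its piece. Each hyperbolic piece stays hyperbolic. Each Seifert piece stays Seifert, and its frontier and its intersection with the faces stay incompressible. Hence the body is irreducible, and its sutures and the faces of $N_0$ are incompressible. A Seifert piece which meets a face and receives a plug gains a singular fibre of order at least three, so it cannot become part of an $I$--bundle. Thus the only possible changes to the decomposition are that Seifert pieces merge or become copies of $T^2 \times I$.
\end{proof}

We call the instances produced in this way \emph{geometric}.

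\subsection{Faces}

Write $Y^\circ$ for $Y$ with an open disk removed. We say that a large surface $Y$ is \emph{absorbed} by a different large surface $Y'$ if $\Nhat$ contains a product $Y^\circ \times I$ running from a face of $Y$ into a face of $Y'$. In this case the word on $Y$ can be slid across the product and merged into the word on $Y'$.

More weakly, $Y$ is \emph{dominated} by $Y'$ if the image in $\pi_1(N(J))$ of the fundamental group of a face of $Y$ is conjugate into that of a face of $Y'$.

\begin{lemma}
\label{lem:dominated}
Suppose that the large surface $Y$ is dominated by $Y'$ in an instance $J$.
\begin{enumerate}
\item If $J$ is geometric then $Y$ is absorbed by $Y'$. Either these surfaces are parallel, or $\xi(Y) < \xi(Y')$ and the end of the product misses a curve of $Y'$.
\item In general, either $Y$ is forgotten in passing to $J^\flat$ or it becomes an absorbed surface of $J^\flat$.
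\end{enumerate}
\end{lemma}

\begin{proof}
First suppose only that the body is irreducible with incompressible sutures, allowing $Y'$ to be small. Give each incompressible face a trivial compression body, and consider the tree dual to the thin faces. The group of our face of $Y$ is the entire stabiliser of the vertex given by its compression body $C$. It also fixes a vertex given by the compression body $C'$ of the face of $Y'$, and so fixes the path between them. In particular it fixes an edge at $C$, so $C$ is trivial. Distinct edges at a compression body have trivial common stabiliser, so the path has length two. Therefore the face of $Y$ is homotopic in $N_0$ into $\partial_- C'$. Up to collars, it is then one end of a product piece whose other end is an essential subsurface of $\partial_- C'$. In particular $Y'$ is large.

For (1), this piece lies in $\Nhat$. After removing a disk containing any feet of $1$--handles, we can extend the product through $C'$. Passing to a thin face, or to a proper essential subsurface, reduces $\xi$. In either case the boundary of the end of the product contains a curve of $Y'$.

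For (2), cutting along spheres and disks decomposes the fundamental group of the body as a free product, with the group of each face conjugate into a factor. Non-trivial subgroups of free factors are conjugate only within a single factor. So domination persists, unless the group of the face of $Y$ is trivial, in which case $Y$ is capped to a sphere. It clearly also persists when a third surface is forgotten. If we forget surfaces only when no other simplification is possible then, by the first paragraph, $Y'$ remains large for as long as $Y$ does. Now apply (1).
\end{proof}

Suppose that $J$ is geometric and that $Y$ is a large surface which is not absorbed. We call $Y$ \emph{fibred} if its faces are the two ends of a product piece. Then the product and the word $f$ determine a monodromy $m \colon Y \to Y$, and we define the \emph{length} of $Y$ to be $\min_x d(x, mx)$. Conjugating $m$ gives an isomorphic instance.

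Otherwise we give each face of $Y$ an anchor.
\begin{itemize}
\item If the face is compressible then we use its compression body.
\item If it is the horizontal boundary of a twisted $I$--bundle piece then we use this bundle.
\item Otherwise it is not the whole of a component of the horizontal boundary of an $I$--bundle piece. We use the rigid anchor consisting of the non-peripheral curves along which it is cut by the decomposition. If there are none then the face lies in a hyperbolic piece and we use its systoles instead.
\end{itemize}
These systoles are standard because, once enough slopes are excluded, the metrics on the face lie in a compact set. We define the \emph{length} of $Y$ to be $d(A^+, fA^-)$, where $(A^\pm, H^\pm)$ are the two anchors. Multiplying $f$ on the left by $H^+$ or on the right by $H^-$ gives an isomorphic instance. Anchors and lengths are canonical, and so are preserved by isomorphisms of geometric instances.

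We can estimate lengths in polynomial time. Use Lemma~\ref{lem:project} to project a curve of $fA^-$ to $x \in A^+$, and then to project $x$ to $y \in fA^-$. For a rigid anchor any standard curve will do. By quasiconvexity, $d(x, y)$ is the length up to bounded error. Moreover, if the length is large then $x$ and $y$ are within bounded distance of the ends of every shortest path between the anchors. In the fibred case let $x$ be the midpoint of a geodesic from a standard curve to its image under $m$, and let $y = mx$. Again $d(x, y)$ is the length up to bounded error.

\subsection{Isomorphisms}

\begin{proposition}
\label{prop:compare}
Fix two templates. There is a $K$ such that we can decide in polynomial time whether geometric instances $J$ and $J'$ of them are isomorphic, provided that none of their large surfaces is absorbed or has length less than $K$.
\end{proposition}

\begin{proof}
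An isomorphism is a homeomorphism $\phi \colon N(J) \to N(J')$ which respects the faces and commutes with the gluing maps. We try each matching of the faces and sutures in turn.

Suppose that $\phi$ takes $Y$ to $Y'$, and compute the curves $x, y$ and $x', y'$ above. If $Y$ is not fibred then $\phi x$ and $\phi y$ are within bounded distance of $x'$ and $y'$. If it is fibred then $\phi x$ is close to the axis of $m'$. Rotating the fibre around its bundle composes $\phi|_Y$ with $m'$. So we may assume that $\phi x$ and $\phi y$ are close to $z$ and $m'z$, for some vertex $z$ of a geodesic $[x', y']$. In either case Lemma~\ref{lem:acylindrical} lists polynomially many candidates for $\phi|_Y$, up to boundary twists. A boundary twist acts oppositely on the two sides of a suture and so does not affect the isotopy class of $\phi$ on $\partial N(J)$. It therefore suffices to decide whether a given map $\psi \colon \partial N(J) \to \partial N(J')$ extends.

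Any extension preserves the decomposition. So first we check that $\psi$ and $\psi^{-1}$ take disk systems for the compression bodies to curves bounding disks. We then compute the induced maps of the thin faces by Lemma~\ref{lem:absorb}. Next we check that the curves of the decomposition are preserved, and use Corollary~\ref{cor:words} to restrict $\psi$ to the subsurfaces between them. It extends over an $I$--bundle piece if and only if it commutes with the covering involutions up to boundary twists. We can test this and compute these twists, which determine the extension on the vertical boundary.

Now consider hyperbolic pieces, which are fillings of fixed pieces $Q$ and $Q'$. If all of the slopes avoid a finite set, depending on $Q$ and $Q'$, then the cores are the only very short geodesics in the doubles. By Mostow rigidity every homeomorphism then comes from one of the finitely many isometries $Q \to Q'$. If some slope does not avoid this set then we build that filling into $Q$ or $Q'$ and repeat. Hence there are boundedly many possibilities for $\phi$ on these pieces, all of them standard. We try each one that agrees with $\psi$.

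What remains is a pair of irreducible graph manifolds, together with a map between their boundary tori. These are described by boundedly many integers, which we have computed. By the classification of graph manifolds \cite{Waldhausen, Neumann}, we decide whether the map extends by merging Seifert pieces with matching fibres and then comparing Seifert invariants and gluing matrices. For torus bundles we compare cyclic continued fractions. This takes polynomial time.
\end{proof}

\section{Descents}

We now introduce two kinds of \emph{descent}. Each preserves $M(J)$ and reduces $c(J)$.

The first is to \emph{delete} a large surface which either has trivial word or is absorbed. In the latter case its word is first merged into that of the absorbing surface.

The second is to \emph{split} a large surface $Y$ with word $f$. By a \emph{path} we will now mean a sequence of curves $c_1, \ldots, c_r$ in which $r \geq 1$ and each $\iota(c_k, c_{k+1})$ are bounded. Suppose that $c_1$ and $f^{-1}(c_r)$ are standard. Let $g_0 = 1$ and $g_r = f$, and for $0 < k < r$ choose $g_k$ so that $g_k^{-1}(c_k)$ and $g_k^{-1}(c_{k+1})$ are standard. Then
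\[ f = (g_0^{-1} g_1) (g_1^{-1} g_2) \cdots (g_{r-1}^{-1} g_r). \]
The $k$th factor takes the standard curve $g_k^{-1}(c_k)$ to a standard curve. It is therefore a standard map composed with one supported off this curve. Building the standard maps into the template, we replace $Y$ by a \emph{stack} consisting of the components of $Y - c_1, \ldots, Y - c_r$, in successive parallel levels. The resulting pair depends only on the path, and not on the $g_k$.

\begin{lemma}
\label{lem:split}
If a surface $Y$ of a geometric instance $J$ has bounded length then, in polynomial time, we can compute a splitting of $Y$ in an instance isomorphic to $J$.
\end{lemma}

\begin{proof}
Compute the curves $x$ and $y$ which estimate the length. Apply Lemma~\ref{lem:absorb} to $x$ and $f^{-1}(y)$ or, in the fibred case, conjugate so that $x$ is standard. The new word moves a standard curve a bounded distance. Split along a geodesic between this curve and its image, using Corollary~\ref{cor:words} to find the new words.
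\end{proof}

\subsection{Peaks}

A \emph{chain} is a sequence of instances in which consecutive terms either satisfy $J \approx J'$ or differ by a descent, in either direction. A family of chains is \emph{bounded} if it uses finitely many templates, and its splittings use the same bounds and the same standard curves. We place no bound on the number of terms or on the sizes of their words. This is harmless, as we will never compute a chain.

In this subsection all descents are drawn from a bounded family. Two descents from instances of complexity $c$ \emph{agree} if their results are joined by a chain, from another bounded family, whose terms all have complexity less than $c$.

\begin{lemma}
\label{lem:omit}
Omitting $c_k$ from a path gives a splitting which agrees with the original one if either:
\begin{itemize}
\item $1 < k < r$ and $\iota(c_{k-1}, c_{k+1})$ is bounded,
\item $k = 1$ and $c_2$ is standard, or
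\item $k = r$ and $f^{-1}(c_{r-1})$ is standard.
\end{itemize}
Furthermore, splittings along any two paths with the same ends agree.
\end{lemma}

\begin{proof}
In each case we may choose $g_{k-1} = g_k$. The surfaces in the $k$th level then have trivial words and can be deleted.

For the last claim it suffices to contract a closed path based at a curve $e$, by omitting and inserting terms, while keeping its length and intersection numbers bounded. Let $v$ grow from a point to all of $e$, passing one crossing at a time. By Lemma~\ref{lem:flow}, at each stage we can go around the path inserting $x_{v'}$ and then omitting $x_v$, for each term $x$ other than the base. At the end every term has bounded intersection number with $e$, and so they can be omitted in turn.
\end{proof}

\begin{lemma}
\label{lem:unique_split}
Suppose that $J$ is geometric and $Y$ is not absorbed. Then all splittings of $Y$, in geometric instances isomorphic to $J$, agree.
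\end{lemma}

\begin{proof}
First suppose that $Y$ is not fibred. By Lemma~\ref{lem:omit} we may extend the path of a splitting so that it runs from $A^+$ to $fA^-$. This property is preserved by isomorphisms. Conversely, any such path defines a splitting once we multiply $f$ by suitable elements of $H^+$ and $H^-$. By Lemma~\ref{lem:omit}, up to agreement this depends only on the ends $(a, b)$ of the path.

Suppose that an element of $H^+$ makes both $a$ and $a' \in A^+$ standard. Then we may insert $a'$ at the start of the path, and so $(a, b)$ and $(a', b)$ agree. The same holds at the other end.

Now take any two pairs of ends $(a, b)$ and $(a', b')$. Join $a$ to $a'$ by a sequence $a_t$ as in Lemma~\ref{lem:connected}. The geodesics $[a, a']$ and $[b, b']$ fellow travel, and $fA^-$ is quasiconvex. So there are curves $b_t \in fA^-$, running from $b$ to $b'$, with $d(a_t, b_t)$ bounded. Apply Lemma~\ref{lem:connected} again to join $b_t$ to $b_{t+1}$. We can now pass from $(a, b)$ to $(a', b')$ by the moves of the previous paragraph, while keeping the two ends a bounded distance apart.

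If $Y$ is fibred then similarly the splitting is determined by a pair of ends $(a, ma)$. By hyperbolicity, $m$ moves each vertex of a geodesic between two such curves a bounded distance. So we need only consider adjacent $a$ and $a'$. Conjugate so that both are standard and take a path $a, a', \ldots, ma, ma'$. Omitting its last term gives the ends $(a, ma)$, and omitting its first gives $(a', ma')$.
\end{proof}

\begin{proposition}
\label{prop:peak}
Suppose that $J$ has complexity $c$ and admits a descent.
\begin{enumerate}
\item If $c(J^\flat) < c$ then the result is joined to $J^\flat$ by a bounded chain whose terms have complexity less than $c$.
\item If $c(J^\flat) = c$ then some large surface of $J^\flat$ is absorbed or has bounded length. Moreover the descent agrees with every descent from an instance $J' \approx J$ of complexity $c$.
\end{enumerate}
\end{proposition}

\begin{proof}
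We first transfer the descent from $J$ to $J^\flat$. If it deletes an absorbed surface then, by Lemmas~\ref{lem:root} and~\ref{lem:dominated}, the result has the same reduced pair as either $J^\flat$ or the result of deleting an absorbed surface from $J^\flat$. Deleting a surface with trivial word agrees with splitting it along a single standard curve. So we may assume that the descent splits a surface $Y$, and we follow it through the steps of Proposition~\ref{prop:geometric}.

Splitting commutes with cutting along spheres, and with any step that passes to an isomorphic instance without changing the word on $Y$. Suppose that a step multiplies this word by a map supported off a standard curve. We first insert that curve at the corresponding end of the path, using Lemma~\ref{lem:omit}. The path then also defines a splitting after the step, with the same resulting pair.

If $c(J^\flat) < c$ then we eventually reach a capping. It produces an instance $J_1 \approx J^\flat$ of complexity less than $c$. If the capped surface is not $Y$ then we split $Y$ in $J_1$. Otherwise $Y$ is capped to a surface $\widehat{Y}$, and we consider the instance which has both the stack and, next to it, $\widehat{Y}$ with trivial word. Its complexity is less than $c$. Deleting or forgetting $\widehat{Y}$ gives the result of our splitting. If $\widehat{Y}$ is large then it absorbs the levels of the stack one at a time, which leads to $J_1$. If it is small then the surfaces of the stack can be capped, within parallel copies of $\widehat{Y}$, until they are small too. So this instance has the same reduced pair as $J_1$. This proves (1).

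If $c(J^\flat) = c$ then there are no cappings. So our descent agrees with a splitting of $J^\flat$ or with the deletion of an absorbed surface from it. This gives the first claim of (2), and we may now assume that $J$ and $J'$ are geometric and isomorphic.

If $Y$ is absorbed then, after splitting it, the levels of its stack can be absorbed one at a time. So splitting $Y$ agrees with deleting it. Together with Lemma~\ref{lem:unique_split}, this shows that any two descents at the same surface agree. It remains to compare one descent at $Y$ with one at a different surface $Z$.

If neither surface is absorbed then we can split both, in either order.

Suppose that $Y$ is absorbed by $Y'$ and that $Z$ is not absorbed. If $Y' \neq Z$ then deleting $Y$ commutes with splitting $Z$. If $Y' = Z$ then these surfaces are not parallel, so by Lemma~\ref{lem:dominated} the end of the product misses a standard curve of $Z$. Insert this curve at the appropriate end of the path for $Z$. After we split $Z$, the outermost level of its stack absorbs $Y$. Deleting $Y$ from there gives the same pair as deleting $Y$ first and then splitting $Z$.

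Finally suppose that $Y$ is absorbed by $Y'$ and $Z$ is absorbed by $Z'$. If $Y' = Z$ and $Z' = Y$ then, by Lemma~\ref{lem:dominated}, these surfaces are parallel and the two deletions have isomorphic results. Otherwise, after deleting $Y$, the surface $Z$ is dominated by $Z'$ or, if $Z' = Y$, by $Y'$. Likewise $Y$ is dominated after deleting $Z$. So by Lemma~\ref{lem:dominated} both results are joined, below complexity $c$, to instances with the same reduced pair as $(M, \calY - Y - Z)$.
\end{proof}

A \emph{peak} of a chain is a block of consecutive terms of equal complexity which is both preceded and followed by a term of lower complexity.

\begin{corollary}
\label{cor:no_peaks}
For each bounded family of chains there is another, joining the same pairs of instances, whose chains have no peaks.
\end{corollary}

\begin{proof}
Let $c$ be the greatest complexity of a peak in the family. The terms of such a peak all have the same reduced pair. Each of its two neighbours either is obtained from it by a descent, or has this reduced pair too. In the latter case the reduced pair has complexity less than $c$. So Proposition~\ref{prop:peak} replaces all of these peaks by chains of complexity less than $c$, drawn from a bounded family. The new family is bounded and its peaks have complexity less than $c$. As complexities are well-ordered, this can be repeated only finitely many times.
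\end{proof}

\subsection{The algorithm}

To obtain a chain in the first place we use the following theorem of Johnson. It extends a bound of Rubinstein and Scharlemann for non-Haken manifolds \cite{RubinsteinScharlemann}. Any bound depending only on $p$ and $q$ would serve.

\begin{theorem}[\cite{Johnson}]
\label{thrm:stabilise}
Any two Heegaard splittings, of genus $p \geq q$, of a closed orientable $3$--manifold have a common stabilisation of genus at most $3p/2 + 2q - 1$. \qed
\end{theorem}

\begin{theorem}
\label{thrm:main}
Fix $g$. There is a polynomial-time algorithm which, given words $f, f' \in \Mod(S)$, decides whether there is an orientation-preserving homeomorphism $M_f \to M_{f'}$.
\end{theorem}

\begin{proof}
We first claim that, for any two templates and any bounded family of chains, there is a polynomial-time test for pairs of instances $(J, J')$ which:
\begin{itemize}
\item accepts if $J$ and $J'$ are joined by a chain in the family, and
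\item accepts only if $M(J)$ and $M(J')$ have the same oriented irreducible summands.
\end{itemize}
We induct on the two complexities. By Proposition~\ref{prop:geometric} we may assume that $J$ and $J'$ are geometric, and by Corollary~\ref{cor:no_peaks} that the chains have no peaks. Let $K$ be larger than both the constant of Proposition~\ref{prop:compare} and the bound on length that Proposition~\ref{prop:peak}(2) gives for this family.

If a surface of either instance is absorbed then delete it. Otherwise estimate the lengths. If one of them may be less than $K$ then it is bounded, and we split that surface using Lemma~\ref{lem:split}. In both cases we pass in polynomial time to one of finitely many templates of lower complexity. Adding this descent to the chains gives another bounded family, so we finish by induction.

In the remaining case we accept exactly when $J$ and $J'$ are isomorphic, using Proposition~\ref{prop:compare}. To see that this is correct, suppose that they are joined by a chain with no peaks. If complexity is not constant along it then, starting from one of its ends, say $J$, the first change is a decrease. As $J$ is reduced, no instance with the same reduced pair has lower complexity. So this decrease is a descent. By Proposition~\ref{prop:peak}(2) some surface of $J$ is absorbed or has length less than $K$, which is not the case. Hence complexity is constant, $J \approx J'$ and so these instances are isomorphic. This proves the claim.

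After stabilising, we may assume that $g \geq 2$. Regard $f$ and $f'$ as instances $J$ and $J'$ of the template whose only surface is $S$. Let $\Sigma$ be obtained by stabilising a parallel copy of $S$, on the side away from $S$, up to genus $4g$. Consider the instance with the word $f$ on $S$ and the trivial word on $\Sigma$. Deleting $\Sigma$ gives $J$. On the other hand $S$ is absorbed by $\Sigma$, and deleting $S$ gives the pair $(M_f, \Sigma)$. If $M_f \cong M_{f'}$ then $(M_f, \Sigma) \cong (M_{f'}, \Sigma)$ by Theorem~\ref{thrm:stabilise}. So in this case $J$ and $J'$ are joined by a chain from a family which depends only on $g$.

Therefore $M_f \cong M_{f'}$ if and only if the test for this family accepts and the first Betti numbers are equal. Indeed, once the irreducible summands match, the Betti numbers count the copies of $S^2 \times S^1$. They can be computed from the actions of $f$ and $f'$ on $H_1(S)$.
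\end{proof}

\section{Knots and links}

Theorem~\ref{thrm:main} applies equally to instances of any fixed connected template. To see this, choose a triangulation whose $1$--skeleton contains a spine of $Y^\circ$ for each surface $Y$. A neighbourhood of this $1$--skeleton is bounded by a Heegaard surface, onto which these surfaces can be pushed disjointly. The words of an instance then combine to give a gluing map.

\begin{corollary}
\label{cor:links}
Fix $n$. There is a polynomial-time algorithm which, given two $n$--strand braid words, decides whether their closures are isotopic as unoriented links in $S^3$. The same holds for plat closures.
\end{corollary}

\begin{proof}
Let $Q$ be a long Dehn filling of one cusp of the Whitehead link exterior, chosen so that $H_1(Q)$ has torsion. This is hyperbolic and does not embed in $S^3$. Its orientation-preserving symmetries act on $H_1(\partial Q)$ by $\pm 1$, and both signs occur. Fix a basis $\mu, \lambda$ of $H_1(\partial Q)$ such that the filling $Q(\lambda)$ is hyperbolic. Given a link $L$, form $M_L$ by attaching a copy of $Q$ to each boundary torus of its exterior, matching $\mu$ and $\lambda$ with the meridian and Seifert longitude.

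The prime summands of $M_L$ correspond to the maximal non-split sublinks of $L$. An unknot contributes $Q(\lambda)$. Every other summand is toroidal, and the attached copies of $Q$ are exactly the pieces of its geometric decomposition which are homeomorphic to $Q$. So a homeomorphism $M_L \to M_{L'}$ gives homeomorphisms between the exteriors of these sublinks which preserve meridians. Hence $M_L \cong M_{L'}$, preserving orientation, if and only if $L$ and $L'$ are isotopic.

Now write each braid as a standard braid followed by a pure one. The pure braid is a word on an $n$--holed disk in the exterior of a standard link. The change in longitudes, which we compute using homology, gives words on the tori $\partial Q$. So $M_L$ and $M_{L'}$ are given by instances of finitely many templates and we may apply Theorem~\ref{thrm:main}.
\end{proof}

\end{document}
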